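\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{coro}[equation]{Corollary}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\FF}{\mathbf F}
\newcommand{\T}{\mathbf T}
\newcommand{\g}{\mathfrak g}
\newcommand{\m}{\mathfrak m}
\newcommand{\dd}{\mathfrak d}
\newcommand{\CL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bZ}{\overline{\Z}_p}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

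\title[Adjoint Euler systems without ordinarity]{Euler systems for adjoint Hilbert modular Galois representations without ordinarity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $f$ be a non-CM Hilbert newform of weights at least $2$. For almost all primes $p$, ordinary or not, we construct an Euler system for the adjoint representation of $f$ whose dual exponentials, over the abelian $p$-extensions unramified at $p$, are the complex twisted adjoint $L$-values. The main step is to show that the equivariant adjoint $L$-value generates the Fitting ideal of the congruence module of the base change of $f$ to such an extension.
\end{abstract}
\maketitle

\section{Introduction}

In \cite{Ur}, Urban used congruences between Hilbert modular forms to attach an Euler system of higher rank to the adjoint representation of a nearly ordinary form. His main theorem relates the bottom class to the characteristic power series of a Selmer group. To reach complex $L$-values, he assumes a conjecture on the Fitting ideals of congruence modules for abelian base change. Euler systems tied only to Selmer groups exist in great generality \cite{BuS}, so the link with $L$-values is the essential question. In this paper we remove the ordinarity hypothesis, and we prove that link over every abelian $p$-extension unramified at $p$.

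Let $F$ be a totally real field of degree $d$. Let $f$ be a Hilbert newform over $F$ with weights $k_\sigma\geq2$ of the same parity. Put $k_0=\max k_\sigma$, and let $S$ be the set of primes dividing the level. Let $\rho_f\colon G_F\to GL_2(O)$ be the associated representation, where $O$ is the ring of integers of a sufficiently large finite extension $K/\Q_p$. Write $\ad(\rho_f)$ for the action on matrices of trace zero and $\g$ for its reduction. We assume throughout:
\begin{itemize}
\item[\bf(FL)] $p\geq7$, $p>2k_0$, and $p$ is unramified in $F$ and prime to the level.
\item[\bf(Big)] Up to conjugation, the projective image of $\rho_f$ lies between $PSL_2(W)$ and $PGL_2(W)$, for an unramified extension $W\subset O$ of $\Z_p$.
\item[\bf(Loc)] $H^0(F_v,\g(1))=0$ for all $v\in S$.
\end{itemize}
If $f$ does not have CM, these conditions hold at all but finitely many primes of its coefficient field; see \cite[App.~B]{Ne} and \cite[\S3]{Ga}.

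For a finite abelian $p$-extension $E/F$, put $\Delta_E=\Gal(E/F)$ and $A_E=O[\Delta_E]$. Let $S_E$ consist of $S$ and the primes $v\nmid p$ that ramify in $E$. We call $E$ \emph{tame} if it is unramified at $p$. Let $\T_E=\ad(\rho_f)\otimes A_E$, where $G_F$ acts on $A_E$ through $\Delta_E\subset A_E^\times$. We view $H^1(E,\ad(\rho_f))=H^1(F,\T_E)$ as an $A_E$-module through $\T_E$; this is inverse to the usual Galois action. Let $\Fr_v$ be an arithmetic Frobenius. For $v\notin S$, let $P_v(X)$ be the cubic polynomial such that $L_v(\ad(\rho_f)\otimes\chi,1)=P_v(\chi(\Fr_v))^{-1}$ for unramified $\chi$. If $v\nmid p$, then $P_v(X)=\det(1-q_v^{-1}X\Fr_v\mid\ad(\rho_f))$.

Suppose $E$ is tame, and let $f_E$ be the base change of $f$. Consider the Hecke algebra of the newforms over $E$ that are congruent to $f_E$, have its weight and central character, and are unramified outside $S_E$. Let $\wp_{f_E}$ be its prime ideal attached to $f_E$. We normalize the action of $\Delta_E$ so that $\wp_{f_E}/\wp_{f_E}^2$ represents the Selmer groups of the modules $\T_E\otimes_{A_E}M$. Choose a generator $\eta_f$ of $\mathrm{Fitt}_O(\wp_f/\wp_f^2)$ and put
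$$\Omega_f=L^S(\ad(\rho_f),1)/\eta_f.$$
When the congruence number formula of \cite{Di} applies, this is the product of canonical periods used in \cite{Ur}, up to the $\Gamma$-factor and a unit. For a character $\chi$ of $\Delta_E$ and $v$ above $\ell\neq p$, put
$$\tau_v(\chi)=-\sum_{x\in(O_F/v)^\times}\chi_v(x)^{-1}e^{2\pi i\,\tr(x)/\ell},\qquad\tau(\chi)=\prod_v\tau_v(\chi).$$
Note that $\tau_v(\chi)=1$ if $\chi$ is unramified at $v$. Define $\CL_{f,E}\in\overline\Q_p[\Delta_E]$ by
$$\chi(\CL_{f,E})=\frac{L^{S_E}(\ad(\rho_f)\otimes\chi,1)}{\tau(\chi)^2\,\Omega_f}.$$
Finally, let $D_E$ be the sum over $v\mid p$ of the Fontaine--Laffaille modules of $\T_E$. Then $\mathrm{Fil}^0D_E$ is free of rank $2d$ over $A_E$. Fix bases $e_{1,E},\dots,e_{2d,E}$ that are compatible as $E$ varies, and let
$$\exp^*\colon H^1(E,\ad(\rho_f))\to\mathrm{Fil}^0D_E\otimes K$$
be the dual exponential map. As usual, $\bigcap^r$ denotes the exterior bidual.

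\begin{thm}\label{thm1}
There are elements $Z_{f,E}\in\bigcap^{2d}_{A_E}H^1(E,\ad(\rho_f))$, indexed by all finite abelian $p$-extensions $E/F$, with the following properties.
\begin{itemize}
\item[(i)] For $E\subset E'$ we have $\mathrm{Cores}^{E'}_E(Z_{f,E'})=\prod_{v\in S_{E'}\setminus S_E}P_v(\Fr_v)\cdot Z_{f,E}$.
\item[(ii)] If $E$ is tame, then
$$\wedge^{2d}\exp^*(Z_{f,E})=\prod_{v\mid p}P_v(\Fr_v)\cdot\CL_{f,E}\cdot e_{1,E}\wedge\dots\wedge e_{2d,E}.$$
\item[(iii)] $Z_{f,E}$ is the image of an $A_E$-basis of $\det^{-1}_{A_E}R\Gamma(O_F[1/pS_E],\T_E)$.
\end{itemize}
\end{thm}

By (i), these classes are norm compatible in cyclotomic towers, so they form an Iwasawa--Euler system. The rank is $2d$ because no condition is imposed at $p$. Imposing one gives analogues of the systems of rank $d$ and of rank $1$ in \cite{Ur}.

\begin{coro}\label{cor}
For $1\leq r\leq2d$ there is an Euler system of rank $r$ for $\ad(\rho_f)$, over the tame extensions, whose image under $\wedge^r\exp^*$ is
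$$p^{k_0(2d-r)}\prod_{v\mid p}P_v(\Fr_v)\cdot\CL_{f,E}\cdot e_{1,E}\wedge\dots\wedge e_{r,E}.$$
\end{coro}

Both statements follow from an equivariant congruence number formula.

\begin{thm}\label{thm2}
For every tame $E$, the element $\CL_{f,E}$ lies in $A_E$ and generates $\mathrm{Fitt}_{A_E}(\wp_{f_E}/\wp_{f_E}^2)$.
\end{thm}

Congruence modules of smaller level are quotients of this one, so their Fitting ideals contain $\CL_{f,E}$. This is the containment predicted in \cite[Conj.~1.4]{Ur}, for tame $p$-extensions, with our normalization of Gauss sums and with no condition of ordinarity. Evaluating at $\chi$ gives the Bloch--Kato formula for $\ad(\rho_f)\otimes\chi$, relative to the period $\Omega_f$.

For the trivial character, that formula comes from the work of Hida, Wiles, Diamond--Flach--Guo \cite{DFG} and Dimitrov \cite{Di}. Tilouine and Urban \cite{TU} treated even quadratic characters of $G_\Q$. Over $\Q$, Loeffler and Zerbes \cite{LZ1,LZ2} constructed Euler systems for the symmetric square from motivic cohomology and related them to $p$-adic $L$-functions at ordinary primes. Another construction is due to Sangiovanni Vincentelli and Skinner; see the introduction of \cite{LZ2}. At non-ordinary primes, still over $\Q$ and with an auxiliary twist, there are the systems of \cite{BLV,BL}. We know of no earlier reciprocity law for an integral adjoint Euler system at non-ordinary primes over a general totally real field.

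One would like (ii) to hold for all totally real abelian extensions. We do not prove this. Our reciprocity law says nothing about characters that are ramified at $p$, or whose order is not a power of $p$. In particular it does not identify a cyclotomic $p$-adic $L$-function, and it does not settle the conjecture of \cite{Ur} in full.

The proof compares two elements of a group ring over a deformation ring. One is the determinant $\cD$ of a Selmer complex, and the other, $\CL$, interpolates the $L$-values. Base change shows that, apart from an auxiliary term, the zeros of $\CL(\chi)$ are zeros of some $\cD(\chi^i)$. In place of a Hida family we use a limit of deformations ramified at auxiliary primes. On this family $\cD$ has only one irreducible factor that matters, and the vanishing of Euler factors forces this factor to divide $\CL$. The trivial character needs a separate argument. The auxiliary primes are modelled on those of Taylor--Wiles, Mazur--Rubin \cite{MR} and Ramakrishna \cite{Ra}. Limits of such primes along an ultrafilter were used by Sweeting \cite{Sw}.

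Section 2 constructs $\cD$ and $\CL$. Section 3 compares them and deduces the theorems.

\medskip\noindent{\bf Notations.}
We fix an isomorphism $\mathbf C\cong\overline\Q_p$. The ring $O$ has uniformizer $\varpi$ and residue field $\FF$, and contains the conjugates of $O_F$. We enlarge it freely, since our assertions descend by faithful flatness. The residue field of $W$ is $\FF_0$, and $\g_0$ is the $\FF_0$-form of $\g$. We write $\epsilon$ for the cyclotomic character and $\dd$ for the different of $F$. The letter $\Sigma$ denotes a finite set of primes containing $S$ and prime to $p$. The group $G_\Sigma$ is the Galois group of the maximal extension unramified outside $\Sigma$, $p$ and $\infty$. The finite group $\Delta_\Sigma$ is the Galois group of the maximal abelian $p$-extension unramified outside $\Sigma$.

\section{Congruence modules and adjoint $L$-values}

\subsection{Deformation rings}
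Let $R_\Sigma$ be the universal ring for deformations of $\bar\rho_f$ to $G_\Sigma$ that have determinant $\det\rho_f$ and are Fontaine--Laffaille above $p$. A \emph{point} of $R_\Sigma$ is an $O$-algebra map to $\overline\Q_p$. We use the following known result.

\begin{thm}\label{RT}
The ring $R_\Sigma$ is a reduced, finite flat complete intersection over $O$. Its points correspond to the newforms $g$ that are congruent to $f$, have its weight and central character, and are unramified outside $\Sigma$.
\end{thm}

Finiteness and modularity are given by \cite[Thm.~5.2]{Ge} and its proof. The standard presentation of $R_\Sigma$ has no more relations than generators, so $R_\Sigma$ is a flat complete intersection. It is reduced because $H^1_f(F,\ad(\rho_g)\otimes\overline\Q_p)=0$ \cite{NT} and the local components of $g$ are generic. In particular $R_\Sigma$ is the Hecke algebra of these forms.

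Our three hypotheses pass to $f_E$ for every tame $E$. We write $R_{E,\Sigma}$ for the corresponding ring over $E$.

\subsection{Selmer complexes}
Put $\Lambda_\Sigma=R_\Sigma[\Delta_\Sigma]$. We regard its elements as functions of pairs $(g,\chi)$. Let $\T$ be the adjoint of the universal deformation, twisted by $G_F\to\Delta_\Sigma\subset\Lambda_\Sigma^\times$. By (FL), both $\T$ and $\T^*(1)$ lie in the Fontaine--Laffaille range. So for $v\mid p$ the cocycles with class in $H^1_f(F_v,\T)$ form a free module $Z^1_f$ of rank $3+[F_v:\Q_p]$. Its formation commutes with base change, and the subgroups $H^1_f$ are compatible with local duality \cite{BK,DFG}.

Let $C_\Sigma$ be the Selmer complex for $G_\Sigma$ with local condition $[\T\to Z^1_f]$ above $p$ and no condition at $\Sigma$. Since $\bar\rho_f$ is odd and $H^0(F,\g)=H^0(F,\g(1))=0$, it is represented by a square matrix $\partial$ placed in degrees $1$ and $2$. Put $\cD_\Sigma=\det\partial$.

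The cokernel of ${}^t\partial$ represents $M\mapsto H^1(C_\Sigma\otimes M)$. Let $E$ be tame and unramified outside $\Sigma$. By Shapiro's lemma, the base change of this cokernel to $R_\Sigma[\Delta_E]$ is $\Omega_{R_{E,\Sigma}/O}\otimes R_\Sigma$. Hence
\begin{equation}\label{fitt}
\mathrm{Fitt}_{A_E}(\wp_{f_E}/\wp_{f_E}^2)=\big(\cD_{S_E}(f,\cdot)\big).
\end{equation}
Since $R_{E,\Sigma}$ is reduced, we also see that $\cD_\Sigma(g,\chi)\neq0$ for all $(g,\chi)$. For $E=F$ we find that $\cD_\Sigma(\cdot,1)$ generates the Jacobian ideal of $R_\Sigma$. By Tate's formula \cite[App.]{MRo}, every $O$-linear form on $R_\Sigma$ is therefore uniquely of the form
\begin{equation}\label{tate}
\mathsf t\longmapsto\sum_g\mathsf t(g)\,y(g)/\cD_\Sigma(g,1),\qquad y\in R_\Sigma,
\end{equation}
and each of these forms takes values in $O$.

For $v\notin\Sigma$ prime to $p$, the quotient of $R\Gamma(F_v,\T)$ by its unramified part is $\Fr_v-1\colon\T(-1)\to\T(-1)$. Thus $\cD_{\Sigma\cup\{v\}}$ maps to a unit times $P_v(\Fr_v)\cD_\Sigma$, where $P_v$ is now formed with the universal deformation. The factors $P_v(\Fr_v)$ are non-zero-divisors, and units lift along the maps $\Lambda_{\Sigma'}\to\Lambda_\Sigma$. Using a cofinal chain of sets, we normalize the $\cD_\Sigma$ so that for all $\Sigma\subset\Sigma'$
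\begin{equation}\label{euler}
\cD_{\Sigma'}\longmapsto\prod_{v\in\Sigma'\setminus\Sigma}P_v(\Fr_v)\cdot\cD_\Sigma.
\end{equation}

\subsection{Twisted adjoint $L$-values}
Define
$$\CL_\Sigma(g,\chi)=\cD_\Sigma(g,1)\,\frac{L^\Sigma(\ad(\rho_g)\otimes\chi,1)}{\tau(\chi)^2L^\Sigma(\ad(\rho_g),1)},\qquad u(g,\chi)=\frac{\CL_\Sigma(g,\chi)}{\cD_\Sigma(g,\chi)}.$$
These numbers are non-zero, by the theorems of Gelbart--Jacquet and Jacquet--Shalika. The functions $\CL_\Sigma$ satisfy \eqref{euler}. So $u(g,\chi)$ does not depend on $\Sigma$, and $u(g,1)=1$. We may take $\eta_f=\cD_S(f,1)$. Then $\CL_{f,E}=\CL_{S_E}(f,\cdot)$, and Theorem \ref{thm2} asserts that $u(f,\cdot)\in A_E^\times$.

\begin{thm}\label{integral}
If $F\neq\Q$, then $\CL_\Sigma\in\Lambda_\Sigma$.
\end{thm}

The proof is a twisted form of Zagier's generalization of the trace formula \cite{Za}, carried out by the doubling method as in \cite{BoS}. For cyclotomic twists of ordinary forms over $\Q$, compare \cite{RSV}.

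Note first that $\tau_v\in\bZ[\Delta_\Sigma]$ has augmentation $1$, so it is a unit. Let $\Gal(\overline\Q_p/K)$ act on the coefficients of group rings. If $v\mid\ell$, an automorphism that acts on $\mu_{\ell^\infty}$ by $a\in\Z_\ell^\times$ multiplies $\tau_v$ by the function $\chi\mapsto\chi_v(a)$.

\begin{lem}\label{DR}
Let $\eta$ be a totally odd quadratic character of $G_F$, of conductor $\dd_\eta$. Then the function $\chi\mapsto\tau(\chi)^{-1}\pi^{-d}(N\dd_\eta)^{1/2}L^\Sigma(\chi\eta,1)$ lies in $O[\Delta_\Sigma]$.
\end{lem}
\begin{proof}
For $v\in\Sigma$, let $\varepsilon_v(\chi)$ be the Gauss integral of $(\chi\eta)_v^{-1}|\cdot|^{-1}$ over the elements of valuation $-\mathrm{ord}_v\dd-\max(1,\mathrm{ord}_v\dd_\eta)$. As a function of $\chi$ it lies in $\bZ[\Delta_\Sigma]$. Since $\chi$ is tame of odd order, $\varepsilon_v(\chi)$ is the local constant of $\chi\eta$ at $s=1$ whenever $\chi\eta$ is ramified at $v$. Otherwise that constant is $-q_vy_v^{-1}\varepsilon_v(\chi)$, where $y_v=\chi\eta(\Fr_v)$. We have
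$$-q_vy_v^{-1}\,\frac{1-y_v/q_v}{1-y_v^{-1}}=1+\frac{(1-q_v)y_v^{-1}}{1-y_v^{-1}}.$$
So the functional equation reads
$$\pi^{-d}(N\dd_\eta)^{1/2}L^\Sigma(\chi\eta,1)=\kappa\,\chi(\gamma)\prod_{v\in\Sigma}\varepsilon_v(\chi)\sum_J\Big(\prod_{v\in J}(1-q_v)y_v^{-1}\Big)L^{\Sigma\setminus J}(\chi^{-1}\eta,0).$$
Here $\kappa\in\bZ^\times$ and $\gamma\in\Delta_\Sigma$ do not depend on $\chi$, and $J$ runs over the subsets of $\Sigma$ on which $\chi\eta$ is unramified.

Fix $J$, and let $I_J\subset\Delta_\Sigma$ be generated by the inertia groups at $J$. By (FL), the CM fields involved do not contain $\mu_p$. By Deligne--Ribet \cite{DR}, the values $L^{\Sigma\setminus J}(\chi^{-1}\eta,0)$ therefore come from an element of $\Z_p[\Delta_\Sigma/I_J]$. Since $|I_J|$ divides $\prod_{v\in J}(q_v-1)$, the term indexed by $J$, extended by zero to the other $\chi$, lies in $\Z_p[\Delta_\Sigma]$.

This proves integrality. For rationality, $\varepsilon_v/\varepsilon_v(1)$ transforms under Galois like $\tau_v$. Also $\kappa\prod\varepsilon_v(1)\in K$, because $\eta$ has root number $1$ and $(N\dd)^{1/2}\in K$.
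\end{proof}

\begin{proof}[Proof of Theorem \ref{integral}]
By \eqref{tate}, we must show that for each $\mathsf t\in R_\Sigma$
\begin{equation}\label{trace}
\chi\longmapsto\sum_g\mathsf t(g)\,\frac{L^\Sigma(\ad(\rho_g)\otimes\chi,1)}{\tau(\chi)^2L^\Sigma(\ad(\rho_g),1)}\quad\text{lies in }O[\Delta_\Sigma].
\end{equation}
We use Tamagawa measures and the standard additive character. We write $\sim$ for equality up to a factor $\kappa\chi(\gamma)$, where $\kappa\in\bZ^\times$ and $\gamma\in\Delta_\Sigma$ depend only on $f$, $\Sigma$ and the choices made in Step 1.

\emph{Step 1: the local data.}
Let $\Pi_g$ be the unitary automorphic representation attached to $g$. For $v\in\Sigma$, let $U_v\subset SL_2(F_v)$ consist of the matrices with diagonal entries in $1+v^i$, upper right entry in $\dd_v^{-1}$, and lower left entry in $v^{i'}$. Let $V_v$ be the group of squares of elements of $1+v^i$. Take $i'\gg i\gg0$, so that in every $\Pi_{g,v}$ the group $U_v$ fixes the vector with Kirillov function $\mathbf 1_{V_v}$. For $v\notin\Sigma$, let $U_v$ be the conjugate of $SL_2(O_{F_v})$ by $\mathrm{diag}(\dd_v^{-1},1)$. Put $U=\prod U_v$, so that $\mathrm{vol}(U)\sim\zeta_F^\Sigma(2)^{-1}$.

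By Chebotarev's theorem, choose a prime $(\alpha)\nmid p\dd$ that splits in the field cut out by $\bar\rho_f$, with $\alpha\gg0$ and $\alpha\in V_v$ for all $v\in\Sigma$. Then $a(g)=\tr\rho_g(\Fr_{(\alpha)})$ is a unit of $R_\Sigma$.

Let $\iota\colon SL_2\times SL_2\to Sp_4$ be the usual embedding, and let $\mathsf P$ be the Siegel parabolic subgroup. Let $\xi\in Sp_4(\Z)$ have lower rows $(1,1,0,0)$ and $(0,0,-1,1)$. The map $h\mapsto\mathsf P\xi\iota(h,1)$ is an open embedding of $SL_2$ in $\mathsf P\backslash Sp_4$. Induce, without normalization, the character $\mat A*0*\mapsto\chi(\det A)|\det A|^{2+s}$ of $\mathsf P$, and take the following section $\phi=\otimes\phi_v$.
\begin{itemize}
\item At infinity, $\phi_v$ is the standard section of scalar weight $2$.
\item For $v\notin\Sigma$, $\phi_v$ is spherical for the conjugate of $Sp_4(O_{F_v})$ by $\mathrm{diag}(\dd_v^{-1},\dd_v^{-1},1,1)$.
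\item For $v\in\Sigma$, $\phi_v$ is supported on $\mathsf P\xi\iota(U_v,1)$ and equals $1$ on $\xi\iota(U_v,1)$.
\end{itemize}
Since $F\neq\Q$, the Eisenstein series of $\phi$ is regular at $s=0$, and its value there is a holomorphic form of weight $2$ \cite[Thm.~7.1]{Sh1}. Let $\mathcal E$ be this value multiplied by $L^\Sigma(\chi,2)L^\Sigma(\chi^2,2)$.

\emph{Step 2: Fourier coefficients.}
Let $\beta=\mat1{b/2}{b/2}\alpha$ be totally positive semi-definite. It is non-singular because $\alpha$ is not a square. Let $\eta$ be the character of $F(\sqrt{-\det\beta})$. The $\beta$-th coefficient of $\mathcal E$ is a product of local integrals. Those at infinity contribute $(16\pi^3)^d(N\det\beta)^{1/2}$.

For $v\notin\Sigma$, the normalized local integral is $L_v(\chi\eta,1)F_{\beta,v}(\chi(\Fr_v)q_v^{-2})$ with $F_{\beta,v}\in\Z[X]$ \cite[\S13]{Sh2}. Suppose $v\mid p$ and $\beta$ is $v$-integral, and put $e=\lfloor\mathrm{ord}_v(\det\beta)/2\rfloor$. As $\beta$ is primitive at $v$, the formula for the binary Siegel series (see \cite{IK}) gives
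$$F_{\beta,v}(X)=\sum_{j=0}^e(q_v^3X^2)^j-\eta(v)q_vX\sum_{j=0}^{e-1}(q_v^3X^2)^j.$$
The denominator at $v$ is thus at most $q_v^e$, and it is cancelled by $(N\det\beta/N\dd_\eta)^{1/2}$.

For $v\in\Sigma$, the values of $\phi_v$ at $s=0$ lie in $\Z[1/q_v][\Delta_\Sigma]$, as functions of $\chi$. The local integral equals the integral over any large lattice \cite{Ka}, so it lies in $\bZ[\Delta_\Sigma]$. For a unit $a$ put $\mathsf d=\mathrm{diag}(a,a,1,1)$. Looking at the lower rows of $\xi$ gives $\phi_v(\mathsf dy\mathsf d^{-1})=\chi_v(a)\phi_v(y)$. Hence $X\mapsto\phi_v\mat0{-1}1X$ is multiplied by $\chi_v(a)$ when $X$ is replaced by $X/a$. It follows that the local integral transforms under Galois like $\tau_v$.

With Lemma \ref{DR}, we conclude that the $\beta$-th coefficient lies in $\pi^{4d}\tau^2O[\Delta_\Sigma]$. By the Iwasawa decomposition, this remains true after translating $\mathcal E$ at places outside $\Sigma$ and prime to $p$.

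\emph{Step 3: the pull-back.}
Define polynomials $G_j$ in $\beta=\mat{a_1}{b/2}{b/2}{a_2}$ by
$$\sum_jG_j(\beta)X^j=(1-bX+a_1a_2X^2)^{-1}.$$
Let $\nabla$ be the holomorphic differential operator that multiplies the $\beta$-th coefficient by $\prod_\sigma G_{k_\sigma-2}(\sigma\beta)$, followed by restriction along $\iota$. It carries weight $2$ to weight $(k_\sigma)$ in each variable \cite[\S3]{EZ}. Let $\mathcal E_\alpha$ be the $\alpha$-th Fourier coefficient of $\nabla\mathcal E$ in the second variable. It lies in the space $M$ of holomorphic forms on $SL_2$ of weight $(k_\sigma)$ and level $U$. We write $c(\cdot,\varphi)$ for the Fourier coefficients of $\varphi\in M$.

The representation $\Pi_g$ is not dihedral, so restriction to $SL_2$ is an isometry on it for the probability measures. By \cite{Rk}, the Hecke eigenspace $M_g\subset M$ of $g$ consists of restrictions of vectors of $\Pi_g$. For $\varphi\in M_g$, the doubling integral \cite{GPR} gives
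\begin{equation}\label{doubling}
\langle\mathcal E_\alpha,\varphi\rangle\sim\mathrm{vol}(U)\prod_\sigma\pi^{4-k_\sigma}(k_\sigma-1)!\cdot L^\Sigma(\ad(\rho_g)\otimes\chi,1)\,\overline{c(\alpha,\varphi)}.
\end{equation}
Indeed, the zeta integral at $v\in\Sigma$ is the integral over $U_v$. At a real place, $\nabla$ sends the automorphy factor $(z_1+2z+z_2)^{-2}$ of $\xi$ to $\pm(2\pi i)^{2-k}(k-1)(k-1)!\,(z_1+z_2)^{-k}$. The kernel $(z_1+z_2)^{-k}$ has reproducing constant $4\pi(2i)^{-k}/(k-1)$, and the Tamagawa measure induces $\pi\,dx\,dy/y^2$.

By Rankin--Selberg, $\|\varphi\|^2$ is $\sim L^\Sigma(\ad(\rho_g),1)\zeta_F^\Sigma(2)^{-1}\prod_\sigma(k_\sigma-1)!\,\pi^{-k_\sigma}$ times the squared $L^2$-norm of its Kirillov function at $\Sigma$. That function is invariant under $\prod V_v$, and its value at $1$ is $c(1,\varphi)$. So $c(1,\cdot)$ vanishes on the orthogonal complement of $\otimes\mathbf 1_{V_v}$. The volume of $V_v$ is a $p$-adic unit. Summing over an orthonormal basis of $M_g$, we get
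$$\sum_\varphi|c(1,\varphi)|^2\sim\frac{\zeta_F^\Sigma(2)}{L^\Sigma(\ad(\rho_g),1)}\prod_\sigma\frac{\pi^{k_\sigma}}{(k_\sigma-1)!}.$$
By the choice of $\alpha$, the coefficient $c(\alpha,\varphi)$ is $c(1,\varphi)$ times a real number $\sim a(g)$. With \eqref{doubling}, this shows that the first coefficient of the $M_g$-component of $\mathcal E_\alpha$ is
$$\sim\pi^{4d}a(g)\,L^\Sigma(\ad(\rho_g)\otimes\chi,1)/L^\Sigma(\ad(\rho_g),1).$$

\emph{Step 4: Hecke operators.}
At the primes $w\notin\Sigma$ not dividing $p\dd\alpha$, there are $p$-integral Hecke operators on $M$ with eigenvalues $\tr\,\ad(\rho_g)(\Fr_w)$. These traces generate $R_\Sigma$. This follows from Carayol's theorem, since $\g$ is absolutely irreducible and is a direct summand of $\mathrm{End}(\g)$.

Every eigensystem on $M$ that is congruent to that of $f$ comes from a point of $R_\Sigma$. To see this, note that it is cuspidal. After twisting, it comes from a newform $g$ such that $\rho_g$ lifts $\bar\rho_f$ and has determinant $\det\rho_f$. At $v\notin\Sigma$, the form $g$ is unramified up to a twist of order at most $2$ on inertia. A ramified twist is impossible at $v\nmid p$, where $\bar\rho_f$ is unramified. At $v\mid p$ it would shift the Fontaine--Laffaille weights of $\bar\rho_f$ by $(p-1)/2$. This is also impossible, since $k_0-1+(p-1)/2\leq p-2$.

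Some operator in the Hecke algebra over $O$ therefore acts on each $M_g$ by $\mathsf t(g)/a(g)$ and kills the rest of $M$. Apply it to $\mathcal E_\alpha$ and take the first coefficient. Steps 2 and 3 give \eqref{trace} up to a constant $\kappa\in\bZ^\times$. Taking $\mathsf t=1$ and $\chi=1$ shows that $\kappa\in K$.
\end{proof}

\subsection{Base change}
Let $X$ be a group of characters of $\Delta_\Sigma$. Let $E$ be the field it cuts out, and let $X^\perp\subset\Delta_\Sigma$ be the subgroup fixing $E$. By Shapiro's lemma, the determinant formed over $E$ maps to a unit times the norm of $\cD_\Sigma$ from $\Lambda_\Sigma$ to $R_\Sigma[X^\perp]$. Let $u_E$ be the function $u$ formed over $E$. The Artin formalism gives
\begin{equation}\label{bc}
u_E(g_E,\psi|_{G_E})=v(g,\psi)\prod_{x\in X}\frac{u(g,\psi x)}{u(g,x)},
\end{equation}
where $v$ is a unit of $R_\Sigma\otimes\bZ[X^\perp]$ of augmentation $1$.

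\begin{prop}\label{divide}
Suppose $F\neq\Q$, and let $\psi$ be any character of $\Delta_\Sigma$. If $O$ contains the values of $\psi$ and of $X$, then in $R_\Sigma$
$$\prod_{1\neq x\in X}\CL_\Sigma(\cdot,x)\quad\text{divides}\quad\prod_{1\neq x\in X}\cD_\Sigma(\cdot,x)\prod_{x\in X}\CL_\Sigma(\cdot,\psi x).$$
\end{prop}
\begin{proof}
Take the element $\CL$ formed over $E$, and evaluate it at $\psi|_{G_E}$. By Theorem \ref{integral} the result lies in $R_{E,\Sigma}$. Up to a unit, its image in $R_\Sigma$ is
$$\prod_{x\in X}\cD_\Sigma(\cdot,x)\,\CL_\Sigma(\cdot,\psi x)/\CL_\Sigma(\cdot,x).$$
It remains to cancel $\CL_\Sigma(\cdot,1)=\cD_\Sigma(\cdot,1)$.
\end{proof}

\section{Congruences and Euler systems}

Until \S\ref{final} we assume $F\neq\Q$. Call $\Sigma$ \emph{admissible} if $q_v\not\equiv\pm1\bmod p$ for all $v\in\Sigma\setminus S$. Our first goal is the following statement.

\begin{prop}\label{key}
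Let $\Sigma_1$ be admissible, let $E$ be tame, and let $1\neq\delta\in\Delta=\Delta_E$. Then $(\delta-1)u\in R_{\Sigma_1}[\Delta]$.
\end{prop}

We fix these data through \S\ref{divis}. Put $R=R_{\Sigma_1}$, let $\rho$ be the universal deformation over $R$, and let $\mathbf P\rho$ be its projectivization.

\subsection{Auxiliary primes}
By \cite[Main Theorem]{Ma}, and because $SL_2(\Z_p)$ is perfect, we may assume that $\rho(G_{F^{ab}})\supset SL_2(\Z_p)$. Let $F^{(p)}$ be the maximal abelian pro-$p$ extension of $F$, and let $L$ be the field cut out by $\g_0$ and $\mu_p$.

\begin{lem}\label{cheb}
(i) If $M/F(\mu_p)$ is an abelian pro-$p$ extension, then $\mathbf P\rho(G_M)=\mathbf P\rho(G_{F(\mu_p)})$.

(ii) Let $H\subset H^1(F,\g_0)$ and $H^*\subset H^1(F,\g_0(1))$ be finite $\FF_0$-subspaces. Then the following map is surjective:
$$G_L\to\mathrm{Hom}_{\FF_0}(H,\g_0)\times\mathrm{Hom}_{\FF_0}(H^*,\g_0(1))\times\Gal(F^{(p)}/F).$$
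\end{lem}
\begin{proof}
The group $\mathbf P\rho(G_{F(\mu_p)})$ reduces to $PSL_2(\FF_0)$ or $PGL_2(\FF_0)$. The graded pieces of its congruence filtration are sums of copies of $\g_0$. So it has no quotient of order $p$, which gives (i).

For (ii), restriction to $G_L$ is injective on $H$ and $H^*$ because $H^1(SL_2(\FF_0),\g_0)=0$. The modules $\g_0$ and $\g_0(1)$ are simple over $\FF_p[G_F]$ with endomorphism field $\FF_0$, and $L\cap F^{(p)}=F$. So each of the three projections is surjective. Finally $\g_0$, $\g_0(1)$ and $\FF_p$ are pairwise non-isomorphic, as $[F(\mu_p):F]=p-1>2$.
\end{proof}

\begin{lem}\label{twist}
Let $\Sigma_0$ be a finite set of primes, let $\tilde E$ be tame, and let $\tilde\delta\in\Delta_{\tilde E}$. For each $N$ there are a non-empty set of primes $\cT_N$ and a character $\nu_N\colon G_F\to\Z/p^N$ such that:
\begin{itemize}
\item $|\cT_N|$ is independent of $N$, and $\cT_N$ avoids any given finite set;
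\item each $\lambda\in\cT_N$ has Frobenius $\tilde\delta$ in $\tilde E$, and splits in the field cut out by $\mu_{p^N}$ and $\mathbf P\rho\bmod\m_R^N$;
\item $\nu_N$ is totally ramified at each prime of $\cT_N$ and unramified elsewhere;
\item $\nu_N(\Fr_v)$ generates $\Z/p^N$ for each $v\in\Sigma_0$.
\end{itemize}
\end{lem}
\begin{proof}
Let $V\subset F^\times/F^{\times p}$ be the finite group of classes whose valuations outside $\Sigma_0$ are divisible by $p$. A prime $\lambda$ as in the second condition gives a linear form $\phi_\lambda$ on $V$, the $p$-th power residue symbol. Over $F(\mu_p)$, the extensions generated by $V^{1/p}$, by $\tilde E$ and by $\mu_{p^N}$ are linearly disjoint. By Lemma \ref{cheb}(i), we can therefore prescribe $\phi_\lambda$ freely. Choose $\dim V+1$ primes such that the $\phi_\lambda$ span the dual of $V$ and $\sum_\lambda\phi_\lambda+\sum_{v\in\Sigma_0}\mathrm{ord}_v=0$.

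By class field theory, this relation gives a character modulo $p$ with the last two properties. It lifts to $\Z/p^N$ locally at each $\lambda$, since $p^N\mid q_\lambda-1$. As the $\phi_\lambda$ span, there is no global obstruction to a lift unramified outside $\cT_N$.
\end{proof}

\subsection{Construction of a family}
Fix a non-principal ultrafilter on the positive integers $N$. All limits, which are in compact rings, are taken along it. A quantity that takes finitely many values is treated as independent of $N$.

By Lemma \ref{twist} there is a cyclic tame extension $E'$, linearly disjoint from $E$, of degree greater than $|\Delta|$. Let $\psi_0$ be a faithful character of $\Delta_{E'}$. Put $\tilde E=EE'$ and $\tilde\Delta=\Delta_{\tilde E}$. Lift $\delta$ to an element $\tilde\delta$ that generates $\Delta_{E'}$. Then $\psi_0\chi(\tilde\delta)\neq1$ for every character $\chi$ of $\Delta$. Put $\Sigma_0=\Sigma_1\cup S_{\tilde E}$. Enlarge $O$ so that the points of $R$ and the characters of $\tilde\Delta$ take values in $O$.

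Take $\cT_N$ and $\nu_N$ as in Lemma \ref{twist}. Put $t=1+T$, and regard $\nu_N$ as taking values in $t^{\Z_p}/t^{p^N\Z_p}$. The images of $\cD_{\Sigma_0\cup\cT_N}$ and $\CL_{\Sigma_0\cup\cT_N}$ have limits $\cD^0,\CL^0\in R[\tilde\Delta][[T]]$. By \eqref{euler}, their values at $T=0$ are $(1-\tilde\delta)^{3|\cT_N|}$ times $\cD_{\Sigma_0}$ and $\CL_{\Sigma_0}$. So if $\chi(\tilde\delta)\neq1$, the components $\cD^0_{g,\chi}$ and $\CL^0_{g,\chi}$ do not vanish at $t=1$. Let $\cZ$ be the finite set of values of $t$ at which one of these components vanishes. Choose $a\in1+p\Z_p$ with $a\neq1$ and $a^{-1},a^2\notin\cZ$. Put $z(t)=t+t^{-1}-2$.

For each $N$ we now choose three kinds of new primes. All of them split in $\tilde E$ and satisfy $\nu_N(\Fr)=t$. We also prescribe local deformations over $A/\m_A^N$, where
$$A=R[[n,x_1,w_1,\dots,x_m,w_m]].$$

\emph{(a) A Steinberg prime.} By Lemma \ref{cheb}(i), choose $\mathfrak s$ with $q_{\mathfrak s}\equiv a\bmod p^N$ and $\mathbf P\rho(\Fr_{\mathfrak s})\equiv\mat a101\bmod\m_R^N$. We deform $\rho$ at $\mathfrak s$ by sending a generator of tame inertia to $\mat1n01$. Put $\Sigma_b=\Sigma_0\cup\cT_N\cup\{\mathfrak s\}$. At the other primes of $\Sigma_b$ we take the constant deformation.

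\emph{(b) Unipotent primes.} Let $H=H^1(G_{\Sigma_b},\g_0)$ and $H^*=H^1(G_{\Sigma_b},\g_0(1))$. Their dimensions are bounded. Suppose $\gamma\in G_{F(\mu_{p^\infty})}$ satisfies $\mathbf P\bar\rho_f(\gamma)=\mat1101$. Then $\g_0/(\gamma-1)\g_0$ is a line, so evaluation at $\gamma$ gives a pair of linear forms on $H$ and $H^*$. By Lemma \ref{cheb}(ii), we can choose such elements $\gamma_1,\dots,\gamma_m$, trivial on $\tilde E$ and with $\nu_N(\gamma_j)=t$, so that
\begin{equation}\label{twice}
\text{every pair of linear forms occurs exactly twice among their pairs }(b_j,b_j^*).
\end{equation}
Put $\phi_j=\rho(\gamma_j)\mat10{x_j}1$, and let $z_j\in R[[x_j]]$ be the limit of $(\tr\phi_j)^2/\det\phi_j-4$. Its constant term $z_j^0$ lies in $\m_R$, and its linear coefficient is a unit.

Multiply $\gamma_j$ by $\gamma^p$, where $\gamma\in G_{F^{ab}}$ and $\rho(\gamma)=\mat10{py}1$ with $y\in\Z_p$. This preserves the conditions above and translates $x_j$ by $p^2y$. We may therefore assume that
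\begin{equation}\label{generic}
z_j^0(g)\neq z(t)\quad\text{for all }j,\text{ all points }g,\text{ and all }t\in\cZ\cup\{a\}.
\end{equation}
Choose distinct primes $\ell_j$ whose Frobenius elements agree with $\gamma_j$ on all the data above, taken modulo $p^N$ and $\m_R^N$. Let $\phi_j^\circ$ be the trace-zero part of $\phi_j$. We deform $\rho$ at $\ell_j$ by sending Frobenius to $\phi_j$, and a generator of tame inertia to $(1-w_j^2\det\phi_j^\circ)^{1/2}+w_j\phi_j^\circ$.

\emph{(c) Taylor--Wiles primes.} Consider the classes in $H^1(F,\g(1))$ that lie in $H^1_f$ above $p$ and are unramified outside $p$, $\Sigma_b$ and the $\ell_j$. By Lemma \ref{cheb}(ii), there is a set $\cQ$ of primes, of bounded size, at which localization of these classes is injective. We take each $v\in\cQ$ with $q_v\equiv1\bmod p^N$ and with $\bar\rho_f(\Fr_v)$ having distinct eigenvalues in $\FF$. Put $\Sigma_N=\Sigma_b\cup\{\ell_1,\dots,\ell_m\}\cup\cQ$.

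\smallskip
There is a Fontaine--Laffaille deformation $G_{\Sigma_N}\to GL_2(A/\m_A^N)$ that reduces to $\rho$ at $n=x=w=0$ and has the prescribed restrictions, up to conjugation. Indeed, we lift one small extension at a time, as in \cite{Ra}. Local lifts exist above $p$ by smoothness. They exist at $\cQ$, where each deformation is a sum of two tame characters. The dual Selmer group vanishes by (c). So the global obstruction vanishes, and the lift can be adjusted to match the local ones.

Let $\cD,\CL\in A[\tilde\Delta][[T]]$ be the limits of the images of $\cD_{\Sigma_N}$ and $\CL_{\Sigma_N}$. By \eqref{euler}, they specialize at $n=x=w=0$ to $P\cD^0$ and $P\CL^0$, where, up to a unit,
\begin{equation}\label{origin}
P=T^{e+1}(t-a)(t-a^2)\prod_j\big(z_j^0-z(t)\big),\qquad e=m+|\cQ|.
\end{equation}

Now fix a point $g$ of $R$. Put $B_0=O[[T,n]]$ and $s_j=z_j-z(t)$. The components $\cD_\chi$ and $\CL_\chi$ at $(g,\chi)$ lie in the factorial ring
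$$B=O[[T,n,x,w]]=B_0[[s,w]].$$
Modulo $w_j$, the family is unramified at $\ell_j$ and its Euler factor there is $tTs_j$. Hence
\begin{equation}\label{trivzero}
\CL_\chi\in(s_j,w_j).
\end{equation}
Let $P_\chi\in O[[T]]$ be the product of the Euler factors at the primes of $\Sigma_0\setminus S$ where $g$ and $\chi$ are both unramified. It is prime to $\varpi$, and it divides $\CL_\chi$ by \eqref{euler}.

\subsection{Factorization of the determinant}

\begin{prop}\label{factor}
Let $\chi$ be a character of $\Delta$.
\begin{itemize}
\item[(i)] If $\chi(\delta)\neq1$, then $\varpi\nmid\cD_\chi$, and $\cD_\chi=T^e(t-a^2)P_\chi\Psi_\chi\Psi'_\chi$. Here $\Psi_\chi$ is irreducible and lies in $(n,t-a)$, and $\Psi'_\chi|_{w=0}$ is a unit times a product of some of the $s_j$.
\item[(ii)] If $\chi(\delta)\neq1$, then for some $j$ both $\Psi_\chi$ and $\Psi_{\chi^{-1}}$ lie in $(s_j,w_j)$.
\item[(iii)] For every $j$ and every $p$-power root of unity $\zeta\neq1$, we have $\cD_\chi|_{t=\zeta,\,w_j=0}=(z_j-z(\zeta))Y$, where $Y$ is not divisible by $z_j-c$ for any $c$ in the maximal ideal of $\bZ$.
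\end{itemize}
\end{prop}

\begin{proof}
\emph{Step 1: the matrix.}
We first work at level $N$, over $B/\m_B^N$. Represent the Selmer complex by a minimal complex $C$. Represent each $R\Gamma(F_v,\T)$ by a minimal complex $K_v$, with last differential $\partial_v\colon K_v^1\to K_v^2$. By (c) and Poitou--Tate duality, the map $H^2(C\otimes\FF)\to\bigoplus_{v\in\Sigma_N}H^2(F_v,\g)$ is bijective. So $C^2\cong\bigoplus K_v^2$, and in suitable bases
\begin{equation}\label{matrix}
\cD_\chi=\det\big((\textstyle\bigoplus_v\partial_v)\circ\loc\big),\qquad\loc\colon C^1\to\textstyle\bigoplus_vK_v^1.
\end{equation}
The reduction of $\loc$ is the localization map on the residual Selmer group. The matrices have bounded size, so we may pass to the limit. The cokernel of $\partial_v$ is $L_v=\T(-1)_{G_{F_v}}$, which we now compute.

For $v\in\cQ$ we have $L_v=B/(T)$.

At $\ell_j$ and at $\mathfrak s$, Frobenius acts on $\g$ as a regular unipotent element. So the adjoint representation is a cyclic $B[X]$-module, with $X$ acting as Frobenius.
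\begin{itemize}
\item At $\ell_j$ it is $B[X]/\big((X-1)(X^2-(2+z_j)X+1)\big)$. Taking inertia coinvariants kills the submodule $w_j[\phi_j^\circ,\mathfrak{sl}_2]$, which is generated by $w_j(X-1)$. Setting $X=t^{-1}$ gives $L_{\ell_j}=B/T(s_j,w_j)$.
\item At $\mathfrak s$ it is $B[X]/\big((X-a)(X-1)(X-a^{-1})\big)$. Taking inertia coinvariants kills $n$ times the upper triangular matrices, that is, the ideal generated by $n(X-a^{-1})$. Setting $X=a/t$ gives $L_{\mathfrak s}=B/(t-a^2)\big(n,T(t-a)\big)$.
\end{itemize}

At $\ell_j$ and at $v\in\cQ$, the modules $K_v^1$ and $K_v^2$ have ranks $2$ and $1$. We can therefore write
$$\partial_{\ell_j}=T(s_j\xi_j+w_j\eta_j),\qquad\partial_v=T\xi_v,$$
where $(\xi_j,\eta_j)$ is a basis of linear forms and $\xi_v$ is part of one. The reductions of $\xi_j$ and $\xi_v$ have kernel $H^1_{ur}$. Indeed, unramified classes lift along the specialization to $\FF[T]/(T^4)$, where these differentials become $-t^{-1}T^3\xi_j$ and $T\xi_v$.

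The matrix $\partial_b=\bigoplus_{v\in\Sigma_b}\partial_v$ can be taken over $B_0$. If $\chi(\delta)\neq1$, its ideal of maximal minors is
\begin{equation}\label{content}
(t-a^2)P_\chi\,\mathfrak a,\qquad\text{where }\mathfrak a\subset(n,t-a)\text{ has height at least }2.
\end{equation}
To check this, we must show that at the primes of $\Sigma_0\cup\cT_N$ not counted in $P_\chi$, the module $L_v$ comes from a finite $O[[T]]$-module.
\begin{itemize}
\item For $v\in S$, it is zero by (Loc).
\item For $v\in\cT_N$, it is killed by $T$ and by $\chi(\delta)-1$.
\item For $v\in\Sigma_0\setminus S$, it is finitely generated over $O$, because $\nu_N(\Fr_v)$ is a generator. It is torsion if $\chi$ is ramified at $v$ and $g$ is not. If $g$ is ramified at $v$, then by admissibility $g$ is Steinberg there and $q_v^2\not\equiv1\bmod p$, so it is again torsion.
\end{itemize}

\emph{Step 2: residual forms.}
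Let $B_0\to V$ be a local map to a valuation ring, under which the maximal minors of $\partial_b$ generate a non-zero ideal $(\kappa)$. Over $V$ we can write $\partial_b$ as a surjection followed by a square matrix of determinant $\kappa$. Let $\FF'$ be the residue field of $V$, and let $\cM\subset\bigoplus_{v\in\Sigma_b}H^1(F_v,\g)\otimes\FF'$ be the residual kernel of the surjection.

By \eqref{matrix}, $T^{-e}\cD_\chi$ becomes $\kappa$ times an element of $\prod_j(s_j,w_j)V[[s,w]]$. Let $I_\cM\in\FF'[s,w]$ be the reduction of the part of degree $m$ of this element. It is linear in each pair $(s_j,w_j)$. Explicitly, it is the determinant on $C^1\otimes\FF'$ of the equations of $\cM$, the forms $\xi_v$, and the forms $s_j\xi_j+w_j\eta_j$.

At $s_j=1$ and $w_j=0$ for all $j$, the kernel of this matrix is the Selmer group $H_\cM\subset H\otimes\FF'$ with local condition $\cM$. By Poitou--Tate duality, the relations among its rows form the dual Selmer group $H_\cM^*\subset H^*\otimes\FF'$. The coefficient of the row of $\ell_j$ in a relation is a fixed non-zero multiple of $b_j^*$. Let $r$ be the common dimension of $H_\cM$ and $H^*_\cM$. Then $I_\cM(1,w)$ vanishes to order at least $r$, and its term of degree $r$ is a non-zero multiple of
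$$\det\Big(\sum_j\kappa_jw_j\,b_j\otimes b_j^*\Big)\quad\text{on }H_\cM\times H_\cM^*,\qquad\text{with all }\kappa_j\neq0.$$
By \eqref{twice}, the tensors $b_j\otimes b_j^*$ span all bilinear forms, even if one index is omitted. So this is the generic determinant composed with a surjective linear map. We draw three conclusions.
\begin{itemize}
\item[($\alpha$)] $I_\cM|_{w_j=0}\neq0$ for every $j$.
\item[($\beta$)] If $r\geq1$, the lowest term of $I_\cM(1,w)$ is irreducible. It involves $w_j$ exactly for $j$ in the set $J(\cM)=\{j: b_j|_{H_\cM}\neq0\text{ and }b_j^*|_{H^*_\cM}\neq0\}$.
\item[($\gamma$)] Any two sets $J(\cM)$ with $r\geq1$ meet. This holds by \eqref{twice}, since a vector space is not a union of two proper subspaces.
\end{itemize}

To prove (iii), take $V=O[\zeta]$, with $t\mapsto\zeta$ and $n\mapsto p$. Every $L_v$ with $v\in\Sigma_b$ becomes torsion. At $\cT_N$ this is because $\zeta\neq1$, and at $\Sigma_0$ it is because $g$ is generic. By ($\alpha$), the image of $Y$ is a non-zero constant times an element outside $(\m_V,z_j)$. This gives (iii).

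\emph{Step 3: the factors.}
Suppose $\chi(\delta)\neq1$, and put $\Phi=\cD_\chi/\big(T^e(t-a^2)P_\chi\big)$. By \eqref{matrix} and \eqref{content}, $\Phi\in\mathfrak a\prod_j(s_j,w_j)$. Let $I\in B_0[s,w]$ be its part of degree $m$.

For a prime $\mathfrak p\subset B_0$ of height one, choose a valuation ring $V\subset B_{0,\mathfrak p}$ that dominates $B_0$. By Step 2, $I$ is a unit of $B_{0,\mathfrak p}$ times a polynomial over $V$ with reduction $I_\cM\neq0$. So the coefficients of $I$ have no common factor. In particular $\varpi\nmid\cD_\chi$.

Write $\Phi=\prod\Phi_i$ with each $\Phi_i$ irreducible. Let $I_i$ be the initial form of $\Phi_i$ in $(s,w)$, so that $I=\prod I_i$. There is a partition of $\{1,\dots,m\}$ into sets $J_i$ such that $I_i$ is linear in $(s_j,w_j)$ for $j\in J_i$ and does not involve the other pairs. No $J_i$ is empty, since the coefficients of $I$ are coprime. The prime ideal $(s_j,w_j)$ contains $\Phi$, and the only factor it can contain is the one with $j\in J_i$. Hence
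$$\Phi_i|_{w=0}=Y_i\prod_{j\in J_i}s_j,$$
where $Y_i\in B_0[[s]]$ has constant term $y_i=I_i(1,0)$.

Call $\Phi_i$ \emph{essential} if $y_i$ is not a unit. In that case, take $\mathfrak p$ containing $y_i$, and take $V$ as above. Scale $I_i$ by a unit of $B_{0,\mathfrak p}$ so that it becomes primitive over $V$. Its reduction divides $I_\cM$. It also vanishes at $(1,0)$, because $\mathfrak pB_{0,\mathfrak p}\subset\m_V$. So $r\geq1$, and $J_i\supset J(\cM)$ by ($\beta$). By ($\gamma$), at most one factor is essential.

Some factor lies in the prime ideal $(n,t-a)$, and it is essential. Call it $\Psi_\chi$, and let $\Psi'_\chi$ be the product of the others. This proves (i). Applying ($\gamma$) to the spaces $\cM$ found for $\chi$ and for $\chi^{-1}$ proves (ii).
\end{proof}

\subsection{Divisibility}\label{divis}

\begin{prop}\label{match}
If $\chi$ is a character of $\Delta$ with $\chi(\delta)\neq1$, then $\Psi_\chi$ divides $\CL_\chi$.
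\end{prop}
\begin{proof}
Take $j$ as in Proposition \ref{factor}(ii). Let $\zeta$ be a root of unity of order $p^c>|\Delta|$. Consider the prime ideal $\mathfrak z=(w_j,z_j-z(\zeta))$ of $O[\zeta][[n,x,w]]$.

For each character $\chi'$ of $\Delta$, the element $\CL_{\psi_0\chi'}$ is non-zero modulo $w_j$, by \eqref{origin}. It is therefore non-zero modulo $\mathfrak z$ for all but finitely many $\zeta$. Fix such a $\zeta$. A non-zero power series in $T$ has finitely many zeros. So for a $p$-power root of unity $\zeta'$ of large order, none of the elements $\CL_{\psi_0\chi^i}|_{t=\zeta'\zeta^i}$ lies in $\mathfrak z$.

Apply Proposition \ref{divide} at level $\Sigma_N$, with $X$ generated by $\chi\cdot\nu_N|_{t=\zeta}$ and with $\psi=\psi_0\cdot\nu_N|_{t=\zeta'}$. Passing to the limit, we find that in $O[\zeta'][[n,x,w]]$
$$\prod_{i\neq0}\CL_{\chi^i}|_{t=\zeta^i}\quad\text{divides}\quad\prod_{i\neq0}\cD_{\chi^i}|_{t=\zeta^i}\prod_i\CL_{\psi_0\chi^i}|_{t=\zeta'\zeta^i},$$
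where $i$ runs over $\Z/p^c$. We have $z(\zeta^i)=z(\zeta)$ only for $i=\pm1$. By Proposition \ref{factor}(iii), the right-hand side is therefore non-zero. It is the product of $\Psi_\chi|_{t=\zeta}$, $\Psi_{\chi^{-1}}|_{t=\zeta^{-1}}$, and an element outside $\mathfrak z$.

By \eqref{trivzero}, $\CL_\chi|_{t=\zeta}$ has an irreducible factor in $\mathfrak z$. This factor is prime to $p$, and it divides $\Psi_\chi|_{t=\zeta}$ or $\Psi_{\chi^{-1}}|_{t=\zeta^{-1}}$. The same alternative occurs for infinitely many $\zeta$. Accordingly let $\Psi$ be $\Psi_\chi(t)$ or $\Psi_{\chi^{-1}}(t^{-1})$. The ideal $(\Psi,\CL_\chi)$ lies in infinitely many primes of $B$ of height $2$, so its height is $1$. As $\Psi$ is irreducible, it divides $\CL_\chi$.

The second alternative would give $\CL_\chi\in(n,t-a^{-1})$. But $P\CL^0_{g,\chi}$ does not vanish at $t=a^{-1}$, by \eqref{origin}, \eqref{generic} and the choice of $a$. So $\Psi=\Psi_\chi$.
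\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Let $\mathcal O$ be the image of $R[\Delta]$ in the product of the components $(g,\chi)$ with $\chi(\delta)\neq1$. It is a local ring, finite and flat over $O$. It suffices to show that the image of $u$ lies in $\mathcal O$. Put
$$h=T^e(t-a^2)\prod_{g,\chi}\Psi'_{g,\chi}\in B,$$
the product being over these components. The elements $P_\chi$ and $\Psi_\chi$ are coprime, and both divide $\CL_\chi$. Hence $h\CL=U\cD$ for some $U\in\mathcal O[[T,n,x,w]][1/p]$. The element $\cD$ is non-zero modulo $\m_{\mathcal O}$, so it is a non-zero-divisor modulo $\varpi$. It follows that $U$ has coefficients in $\mathcal O$.

Set $n=x=w=0$ and cancel $P$. We get $h^0\CL^0=U^0\cD^0$ in $\mathcal O[[T]]$. Here $h^0\in O[[T]]$ is a unit times a product of factors $T$, $t-a^2$ and $z_j^0(g)-z(t)$. So $h^0$ is prime to $\varpi$. By \eqref{generic} and the choice of $a$, it has no zero in $\cZ$. It therefore divides each component of $U^0$. By Weierstrass division, it divides $U^0$ in $\mathcal O[[T]]$. Thus $\CL^0\in\cD^0\mathcal O[[T]]$, and setting $T=0$ finishes the proof.
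\end{proof}

Since $\delta$ was arbitrary, the coefficients of $u$ are all congruent modulo $R$. Let $\mathbf e$ be the idempotent of the trivial character of $\Delta_E$. For every admissible $\Sigma$ and every tame $E$ we obtain
\begin{equation}\label{flat}
u=u^\flat+c\,\mathbf e,\qquad u^\flat\in R_\Sigma[\Delta_E],\quad c\in R_\Sigma.
\end{equation}
Here $c$ is integral because $u(g,1)=1$, and it is well defined modulo $|\Delta_E|$.

\subsection{The trivial character}

\begin{prop}\label{unram}
If $E/F$ is an everywhere unramified abelian $p$-extension, then $u(f,\cdot)\in A_E^\times$.
\end{prop}
\begin{proof}
Let $p^N=|\Delta_E|$, and let $\Sigma$ be admissible. Now $\Delta_E$ is a quotient of $\Delta_\Sigma$, so we may multiply \eqref{flat} by $\cD_\Sigma$. Theorem \ref{integral} then gives $c\,\cD_\Sigma(\cdot,1)\in p^NR_\Sigma$. By \eqref{tate},
\begin{equation}\label{sum}
\sum_gc(g)\equiv0\pmod{p^N},
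\end{equation}
where $g$ runs over the points of $R_\Sigma$. We isolate one term of this sum, following \cite{Ra,Kh}.

Choose $b\in\Z_p^\times$ with $b^4\not\equiv1\bmod p$. There is an element $\gamma\in G_F$ with $\epsilon(\gamma)=b^2$ and $\mathbf P\rho_f(\gamma)=\mathrm{diag}(b^2,1)$. To find it, square an element on which $\epsilon$ equals $b$, and use (Big) to correct it by an element of $G_{F^{ab}}$. Let $v$ be a prime whose Frobenius is close to such an element. The local deformations that are twists of $\mat\epsilon*01$ form a smooth condition, which $\rho_f\bmod p^N$ satisfies. Its tangent space is a line complementary to $H^1_{ur}(F_v,\g)$.

We have $H^1(SL_2(W),\g)=0$ by \cite[\S3]{Ma}. So non-zero classes in $H^1(F,\g)$ and $H^1(F,\g(1))$ remain non-zero over the field cut out by $\ad(\rho_f)$ and $\epsilon$. We can thus choose $v$ so that a given non-zero Selmer class and a given non-zero dual Selmer class are both non-zero at $v$. Imposing the new condition at $v$ lowers the common dimension of the two Selmer groups by one. Repeating this, we reach a set $Q$ for which both groups vanish.

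By (Loc) all the local conditions are smooth, so the resulting deformation ring is $O$. Its point $g_Q$ is congruent to $f$ modulo $p^N$. By genericity, $g_Q$ is ramified at every prime of $Q$. It is the only such point of $R_{S\cup Q}$, since every ramified lift at a prime of $Q$ satisfies the new condition.

The sets $S\cup Q'$ with $Q'\subset Q$ are admissible. Inclusion--exclusion in \eqref{sum} gives $c(g_Q)\equiv0\bmod p^N$, and so $c(f)\equiv0\bmod p^N$. Thus $u(f,\cdot)\in A_E$. It is a unit because its augmentation is $1$.
\end{proof}

\begin{prop}\label{unit}
For every tame $E$, we have $u(f,\cdot)\in A_E^\times$.
\end{prop}
\begin{proof}
Write $u(\chi)=u(f,\chi)$. By \eqref{flat} and compactness, there is an element $u^\flat\in\varprojlim_{E\text{ tame}}A_E$ with $\chi(u^\flat)=u(\chi)$ for all $\chi\neq1$. We must show that its augmentation $c_0$ is $1$.

Let $E_1$ and $E_2$ be cyclic tame extensions of degree $p^N$ with disjoint ramification, each totally ramified at some prime. Such fields exist by Lemma \ref{twist}. Let $D\subset\Delta_{E_1}\times\Delta_{E_2}$ be the graph of an isomorphism. Then $E_1E_2$ is everywhere unramified over the fixed field of $D$. Apply Proposition \ref{unram} over that field, together with \eqref{bc}. We get
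\begin{equation}\label{genus}
\prod_{x\in D^\perp}u(\psi x)=\psi(v)\prod_{x\in D^\perp}u(x)
\end{equation}
for all characters $\psi$ of $\Delta_{E_1E_2}$, where $v\in\bZ[D]$ has augmentation $1$.

First take $N=1$. The sums of $\mathrm{ord}_p\,u$ over the cosets of $D^\perp$ are all equal, for each $D$. So the Fourier transform of $\mathrm{ord}_p\,u$ is supported on the two coordinate axes. Since $u(1)=1$, this means that
$$\mathrm{ord}_p\,u(\chi_1\chi_2)=\mathrm{ord}_p\,u(\chi_1)+\mathrm{ord}_p\,u(\chi_2)$$
for ramified tame characters $\chi_1,\chi_2$ of order $p$ with disjoint ramification.

Suppose $u^\flat$ is not a unit. Then $\mathrm{ord}_p\,u(\chi)\geq\theta$ for some $\theta>0$ and all $\chi$ of order $p$. Fix a ramified $\chi_0$ of order $p$. Let each of $\chi_1,\dots,\chi_m$ be a product of $m$ ramified characters of order $p$, all with disjoint ramification away from that of $\chi_0$. The sum
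$$\sum_{J\subset\{1,\dots,m\}}(-1)^{|J|}u\Big(\chi_0\prod_{j\in J}\chi_j\Big)$$
is the integral of $\chi_0\prod_j(1-\chi_j)$ against $u^\flat$. So its valuation is at least $m/(p-1)$. Each term with $J\neq\emptyset$ has valuation at least $m\theta$. Letting $m$ grow gives $u(\chi_0)=0$, which is false. So $u^\flat$ is a unit.

Now let $N$ be arbitrary, and put $\kappa=\prod_{x\in D^\perp}u(x)$, which is a unit. By \eqref{genus}, the norm of $u^\flat$ to $O[D]$ agrees with $\kappa v$ at all non-trivial characters of $D$. At the trivial character the two differ by $(c_0-1)\kappa$. Both elements are integral, so $p^N$ divides $c_0-1$. Hence $c_0=1$.
\end{proof}

\subsection{Proof of the main Theorems}\label{final}

\subsubsection{Proof of Theorem \ref{thm2}}
If $F\neq\Q$, combine \eqref{fitt} with Proposition \ref{unit}.

Let $F=\Q$ and $\ell\in\{2,3\}$. Choose a real Galois extension $M/\Q$ with group $G=(\Z/\ell)^2$, in which $p$ and the primes of $S_E$ split completely. Let $M_0,\dots,M_\ell$ be its subfields of degree $\ell$. Our hypotheses hold over all these fields, and they are linearly disjoint from $E$. Since $p\neq\ell$, we have
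$$\bigoplus_i\Z_p[\Gal(M_i/\Q)]\cong\Z_p[G]\oplus\Z_p^{\,\ell}.$$
The $L$-values, the Gauss sums and the Selmer complexes satisfy the corresponding relations. So $u^\ell$ equals $u_M^{-1}\prod_iu_{M_i}$ up to a unit of $A_E$. Thus $u^2$ and $u^3$ lie in $A_E^\times$, and so does $u$.\qed

\subsubsection{Proof of Theorem \ref{thm1}}
Let $E$ be any finite abelian $p$-extension. The complex $R\Gamma(G_{S_E},\T_E)$ is represented by a map $A_E^{r+2d}\to A_E^r$ in degrees $1$ and $2$. Taking maximal minors gives a map from its inverse determinant to $\bigcap^{2d}H^1(E,\ad(\rho_f))$. These determinants form a projective system with surjective transition maps. A compatible system of bases maps to classes $Z'_E$ that satisfy (i) \cite[\S2]{BuS}.

Now let $E$ be tame. Let $D^*$ be the sum over $v\mid p$ of the Fontaine--Laffaille modules of $\T_E^*(1)$. By local duality and \cite[\S4]{BK}, the cone of $C_{S_E}\otimes A_E\to R\Gamma(G_{S_E},\T_E)$ is the dual of $1-\varphi\colon\mathrm{Fil}^0D^*\to D^*$, placed in degrees $1$ and $2$. In this description, $\exp^*$ sends a linear form $y$ on $D^*$ to $\pm\,y\circ(1-\varphi)$, which is a form on $D^*/\mathrm{Fil}^0D^*$.

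So $\exp^*$ identifies the inverse determinant of the cone with $\det(1-\varphi\mid D^*)\cdot\bigwedge^{2d}\mathrm{Fil}^0D_E$. This factor is $\prod_{v\mid p}P_v(\Fr_v)$. The Selmer complex is acyclic after inverting $p$, and it contributes the factor $\cD_{S_E}(f,\cdot)$. By Theorem \ref{thm2},
$$\wedge^{2d}\exp^*(Z'_E)=v_E\prod_{v\mid p}P_v(\Fr_v)\cdot\CL_{f,E}\cdot e_{1,E}\wedge\dots\wedge e_{2d,E},\qquad v_E\in A_E^\times.$$
The classes $Z'_E$ and the non-zero-divisors $\CL_{f,E}$ satisfy the same norm relations. So the $v_E$ define a unit of $\varprojlim_{E\text{ tame}}A_E$. Lift it to a unit of the limit over all $E$, and divide the system $(Z'_E)$ by this lift. The result has the three required properties.\qed

\subsubsection{Proof of Corollary \ref{cor}}
We have $p^{k_0}\varphi(D^*)\subset D^*$. So the coordinates of $p^{k_0}\exp^*$ in the bases $e_{i,E}$ are linear forms with values in $A_E$, and they are compatible with corestriction. Contracting $Z_{f,E}$ with the last $2d-r$ of them gives the required system, up to a sign.\qed

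\end{document}
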